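\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[left=2.3cm,right=2.3cm,top=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{fact}{Fact}
\newtheorem{definition}[fact]{Definition}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\hg}{\hat\gamma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\title{Multiplicative chaos and the maximum of the potential of log-gases in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
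We consider $N$ points on the sphere $\bS^d$, $d\ge2$, with joint density proportional to $\prod_{i<j}|x_i-x_j|^\beta$. For every $d$ and every $\beta>0$, we prove that the maximum of the centered logarithmic potential is $\sqrt{2/\beta d}\,(\log N-\frac34\log\log N)$ up to a tight error. We also prove that the powers of $\prod_j|z-x_j|$ converge to Gaussian multiplicative chaos in the subcritical and critical phases. This holds for every $\beta$ when the distance from $z$ to the sphere is much larger than the spacing of the points, and on the sphere itself when $\beta\le2$. No integrable structure is used. Both results follow from a theorem which replaces all but the microscopic scales of the potential by an independent Gaussian field.
\end{abstract}

\maketitle
\tableofcontents

\section{Intro}

\subsection{Main results}
Let $\bS=\bS^d$ be the unit sphere of $\bR^{d+1}$, with uniform probability measure $\sigma$. The \emph{log-gas} at inverse temperature $\beta>0$ is the probability measure
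\begin{equation}\label{gas}
\frac1{Z_N(\beta)}\prod_{1\le i<j\le N}|x_i-x_j|^\beta\prod_{j=1}^N\sigma(\dd x_j),\qquad (x_1,\dots,x_N)\in\bS^N .
\end{equation}
For $d=1$, this is the circular $\beta$-ensemble (C$\beta$E). For $d=2$, it is the Coulomb gas on the sphere. In any dimension, the modulus of the characteristic polynomial has an obvious counterpart, and we set
\[
\X_N(z)=\prod_{j=1}^N|z-x_j|,\qquad h_N(z)=\log\X_N(z)-\bE\log\X_N(z),\qquad |z|\le1 .
\]

Lambert and Najnudel \cite{LN} proved that for $d=1$, the normalized powers of $\X_N$ converge to Gaussian multiplicative chaos (GMC) in the whole subcritical phase. Their proof rests on the independence of the Verblunsky coefficients, which is special to the circle, and they asked what happens for two-dimensional Coulomb gases. Behind this lies a broader question: are multiplicative chaos and the Fyodorov--Hiary--Keating asymptotics for the maximum \cite{FHK} consequences of the logarithmic repulsion alone? The case $d\ge3$ is a good test, because the logarithm is then no longer the Coulomb kernel and there is no complex structure to exploit.

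\medskip

From now on, $d\ge2$ and $\beta>0$ are fixed. We write
\[
\e=N^{-1/d},\qquad \hg=\frac{\gamma}{\sqrt{2\beta d}},\qquad a_s=(1-s)a\quad\text{for }a\in\bS,\ s\in[0,1].
\]
Thus $\e$ is the typical spacing of the points and $a_s$ is the point at depth $s$ below $a$. Our first result holds at every temperature.

\begin{theorem}\label{thm:max}
Let $m_N=\sqrt{\frac2{\beta d}}\big(\log N-\frac34\log\log N\big)$. For all $d\ge2$ and $\beta>0$, the sequence
\[
\max_{a\in\bS}h_N(a)-m_N
\]
is tight. If $\hg>1$, then $\log\big(N\int e^{\gamma h_N}\dd\sigma\big)-\gamma m_N$ is also tight.
\end{theorem}

Let $g(x,y)=-\log|x-y|+c_d$, where $c_d$ is chosen so that $\int g(x,y)\sigma(\dd y)=0$. For $-1<\hg\le1$, let $\mu^{\hg}$ be the GMC measure on $(\bS,\sigma)$ associated with the Gaussian field of covariance $\frac{\gamma^2}\beta g=2d\hg^2g$. At the critical point $\hg=1$ we use the Seneta--Heyde normalization; see Fact~\ref{fact:GMC} in Appendix~\ref{A:GMC}. Accordingly, let $\vartheta(s)=1$ if $\hg<1$ and $\vartheta(s)=\sqrt{\log(1/s)}$ if $\hg=1$.

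\begin{theorem}\label{thm:GMC}
Let $d\ge2$ and $-1<\hg\le1$. The following limits hold in law, for the weak topology on measures.
\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item For every $\beta>0$, if $s=s_N\to0$ and $s_N/\e\to\infty$, then
\[
\vartheta(s)\,\frac{\X_N(a_s)^\gamma}{\bE\X_N(a_s)^\gamma}\,\sigma(\dd a)\to\mu^{\hg}(\dd a).
\]
\item If $\beta\le2$ and $\gamma>-d$, then
\[
\vartheta(\e)\,\frac{\X_N(a)^\gamma}{\bE\X_N(a)^\gamma}\,\sigma(\dd a)\to\mu^{\hg}(\dd a).
\]
\end{enumerate}
\end{theorem}

In (i), the ratio $s_N/\e$ may diverge arbitrarily slowly. In (ii), the condition $\gamma>-d$ is necessary for the expectation to be finite. The condition $\beta\le2$ is used only to verify a law of large numbers for local observables, property \eqref{LLN} below, and (ii) holds for every $\beta$ for which this property is true. We do not prove \eqref{LLN} for $\beta>2$. It excludes the coexistence of two phases, which is a real concern if the gas crystallizes at low temperature.

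\medskip

The paper is organized as follows.
\begin{itemize}[leftmargin=*]\setlength\itemsep{.3em}
\item In Subsection~\ref{sec:repl}, we state the Gaussian replacement theorem (Theorem~\ref{thm:repl}) and the two estimates on which it rests (Propositions~\ref{prop:local} and~\ref{prop:stress}).
\item In Section~\ref{sec:interp}, we prove Theorem~\ref{thm:repl} by interpolating in the scale.
\item In Section~\ref{sec:main}, we deduce Theorems~\ref{thm:max} and~\ref{thm:GMC}.
\item In Sections~\ref{sec:local} and~\ref{sec:stress}, we prove the two estimates. In both cases, we move the points independently at random and use that such a move cannot lower the energy by much. These sections do not depend on Sections~\ref{sec:interp} and~\ref{sec:main}.
\end{itemize}
Appendix~\ref{A:sphere} contains the geometric identities that we need. Appendix~\ref{A:GMC} contains the known results on Gaussian fields.

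\subsection{Gaussian replacement; a priori estimates}\label{sec:repl}
Let $\m=\sum_j\delta_{x_j}$ and $\nu=\m-N\sigma$. By rotation invariance, $\bE\nu=0$ and $h_N(z)=\nu(\log|\cdot-z|)$. We drop the index and write $h=h_N$. A cap of radius $s$ contains about $n(s)=Ns^d$ points.

It will be useful to allow microscopic modifications of $h$.

\begin{definition}\label{def:adm}
Let $s\in[\e,1]$ and $H(a)=h(a_s)+\nu(\varphi_a)$, where $\varphi_a(y)$ is a function of $|y-a|$ which may depend on $N$. The field $H$ is \emph{smooth} if, for constants $A_k$ independent of $N$,
\begin{equation}\label{adm}
|\nabla^k\varphi_a(y)|\le A_k\,\e\,(\e+|y-a|)^{-1-k},\qquad k\ge0 .
\end{equation}
It is \emph{admissible} if $\varphi_a$ is smooth away from $a$, \eqref{adm} holds for $|y-a|\ge\e$, and for $|y-a|\le\e$,
\[
\log(|y-a|/\e)-A_0\le\varphi_a(y)\le A_0,\qquad|\nabla\varphi_a(y)|\le A_1/|y-a| .
\]
\end{definition}

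Since $|y-a_\e|^2=\e^2+(1-\e)|y-a|^2$, the restriction of $h$ to $\bS$ is admissible with $s=\e$.

Let $G$ be the integral operator on $L^2(\sigma)$ with kernel $g$. For $|z|,|z'|<1$, put
\[
P_z(y)=\Big(\frac{1-|z|^2}{|y-z|^2}\Big)^d,\qquad \mathcal C(z,z')=\beta^{-1}\sigma(P_z\,GP_{z'}) .
\]
The function $P_z$ is the Poisson kernel of the hyperbolic ball, and $GP_z=-\log|\cdot-z|$ up to a constant. The kernel $\mathcal C$ is the limiting covariance of $h$. For $s\le\tau\le1$, let
\[
V_\tau(a)=H(a)-h(a_\tau)
\]
be the part of $H$ which lives on scales below $\tau$. Let $Y_\tau$ be a centered Gaussian field on $\bS$, independent of the gas, with covariance
\begin{equation}\label{Sigma}
\Sigma_\tau(a,b)=\mathcal C(a_s,b_\tau)+\mathcal C(a_\tau,b_s)-\mathcal C(a_\tau,b_\tau)=-\beta^{-1}\log(|a-b|+\tau)+O(1).
\end{equation}
This estimate and the positivity of $\Sigma_\tau$ are checked in Appendix~\ref{A:sphere}. Observe that $V_1=H$ and $Y_1=0$.

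\begin{theorem}[Gaussian replacement]\label{thm:repl}
Let $d\ge2$, $\beta>0$ and $\gamma\in\bR$. There are $c,C>0$, depending only on $d,\beta,\gamma$ and $(A_k)$, such that the following holds for $\e\le s\le\tau\le1$.
\begin{enumerate}[label=\rm(\alph*),leftmargin=*]
\item If $H$ is smooth, then for every finite positive measure $\lambda\ne0$ on $\bS$ and every $\Phi\in C^2(\bR)$,
\[
\bigg|\bE\Phi\Big(\log\int e^{\gamma H}\dd\lambda\Big)-\bE\Phi\Big(\log\int e^{\gamma(V_\tau+Y_\tau)}\dd\lambda\Big)\bigg|\le C\big(\|\Phi'\|_\infty+\|\Phi''\|_\infty\big)\,n(\tau)^{-c}.
\]
\item If $H$ is smooth, or if $H$ is admissible and $\gamma>-d$, then
\[
\Big|\log\bE e^{\gamma H(a)}-\log\bE e^{\gamma V_\tau(a)}-\tfrac{\gamma^2}2\Sigma_\tau(a,a)\Big|\le Cn(\tau)^{-c}.
\]
\end{enumerate}
\end{theorem}

There is no upper restriction on $\gamma$, and the error remains bounded at the microscopic scale $\tau=\e$. For instance, (b) and Lemma~\ref{lem:exp} show that $\bE e^{\gamma h(a)}\asymp N^{\hg^2}$ for $a\in\bS$, for all $\beta>0$ and $\gamma>-d$.

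\medskip

The first input is a local law. It is expressed through a conformally covariant norm. For $a\in\bS$ and $s\in(0,1]$, put
\begin{equation}\label{inv}
w(y)=\frac{y-a_s}s,\qquad I(y)=a_s-(2-s)\frac{w(y)}{|w(y)|^2},\qquad y\in\bS .
\end{equation}
Here $|w|\ge1$ and $|w|\asymp1+|y-a|/s$. The point $I(y)$ is the other end of the chord through $y$ and $a_s$. The map $I$ is a M\"obius involution of $\bS$ which expands the cap of radius $s$ around $a$ to unit size. We define
\[
\Lambda(a,s)=\sup\big\{|\nu(f)|:\ \|f\circ I\|_{C^{4d}(\bS)}\le1\big\}.
\]

\begin{proposition}[Local law]\label{prop:local}
For $a\in\bS$ and $s\in[\e,1]$, one has $\|\Lambda(a,s)\|_{\Psi2}\lesssim\log(2n(s))$.
\end{proposition}

The second input concerns the response of the energy to a deformation. For a kernel $K$ and a tangent vector field $\psi$, let
\[
Q(K)=\iint_{x\ne y}K(x,y)\,\nu(\dd x)\nu(\dd y),\qquad K_\psi(x,y)=\frac{\langle\psi(x)-\psi(y),x-y\rangle}{|x-y|^2}.
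\]

\begin{proposition}[Isotropy of the stress]\label{prop:stress}
Let $s\in[\e,1]$. Let $\psi$ be supported in $\{|y-a|\le4s\}$, with $|\nabla^k\psi|\le C_ks^{1-k}$ for $k\ge0$. Then $\|Q(K_\psi)\|_{\Psi1}\lesssim n(s)^{1-c}$ for some $c>0$.
\end{proposition}

The local law alone gives the bound $n(s)$. The power saving says that the gas cannot sustain a shear stress, even if it is a solid. It is what makes the errors in Theorem~\ref{thm:repl} summable over the scales.

\subsection{Related results and state of the art}\ 

\paragraph{\bf The circle}
For the C$\beta$E, the tightness of the centered maximum is due to Chhaibi, Madaule and Najnudel \cite{CMN}. Its convergence in law is due to Paquette and Zeitouni \cite{PZ}, and the limit was identified in \cite{LNPZ}. Subcritical chaos is the subject of \cite{LN}, and Fisher--Hartwig asymptotics were obtained in \cite{CMNN}. Our argument does not apply to $d=1$, because one of its error terms is of size $(\e/\tau)^{d-1}$.

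\medskip
\paragraph{\bf Two dimensions, random matrices}
Convergence to GMC is known for random normal matrices \cite{BDHK} and for matrices with independent entries \cite{CL}; see \cite{CFG} for the critical case. The closest work to ours is that of Keles and Lambert \cite{KL}, on the determinantal case $d=\beta=2$ of \eqref{gas}. They prove Fisher--Hartwig asymptotics with explicit constants. They deduce the leading order of the maximum, and Theorem~\ref{thm:GMC}(ii) for $-1<\gamma<2\sqrt2$. They expect the same limit for $-2<\gamma\le-1$, and Theorem~\ref{thm:GMC} confirms this.

\medskip
\paragraph{\bf General temperature}
For planar Coulomb gases, the central limit theorem for linear statistics was proved in \cite{LS,BBNY}. The quantity $Q(K_\psi)$ is the anisotropy, or angle term, of these papers, where it is controlled through expansions of the free energy. Lambert, Lebl\'e and Zeitouni \cite{LLZ} obtained the leading order of the maximum of the potential, together with subcritical chaos for a mesoscopic regularization; see also \cite{Pei}. Microscopic local laws are proved in \cite{AS} for Coulomb gases and in \cite{PS} for more singular Riesz gases. These works use a representation of the energy by an electric field, and they do not cover the logarithmic interaction for $d\ge3$. We know of no earlier result on the maximum or on the chaos of \eqref{gas} for $d\ge3$.

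\medskip
\paragraph{\bf Borrowed ideas}
The use of loop equations for fluctuations goes back to Johansson \cite{Joh}. In \cite{BF,BDHK,KL}, they serve to separate a logarithmic singularity from the larger scales. Our interpolation is modeled on that of Kahane \cite{Kah}. Random moves of the points, combined with Jensen's inequality, are the basis of Thoma's isotropic averaging \cite{Tho}, which we follow in Lemma~\ref{lem:weg}. Proposition~\ref{prop:LLN} is a continuous case of the spectral gap theorem for log-concave polynomials \cite{ALOV}, which we prove by a Bochner identity in the manner of \cite{BCDP}; see also \cite{Zha} for $\beta$-ensembles on the line.

\medskip
\paragraph{\bf Open questions}
\begin{itemize}[leftmargin=*]
\item For which $\beta>2$ does \eqref{LLN} hold?
\item Theorem~\ref{thm:max} gives tightness only. Under \eqref{LLN}, we expect that after a bounded recentering, the maximum converges to a Gumbel variable shifted by a multiple of $\log\mu^1(\bS)$.
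\item We use the symmetries of the sphere throughout. It would be interesting to treat other manifolds and external fields.
\end{itemize}

\subsection{Notations}\label{sec:not}
We assume that $N$ is large. Constants, including those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $d,\beta,\gamma$ and on the constants in the hypotheses. They never depend on $N$, on the scales or on the positions. We write $\|\cdot\|_{\Psi1}$ and $\|\cdot\|_{\Psi2}$ for the sub-exponential and sub-Gaussian Orlicz norms, so that $\|Z^2\|_{\Psi1}=\|Z\|_{\Psi2}^2$.

\medskip\noindent
We fix a smooth $\zeta:\bR_+\to[0,1]$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. The singular part of the logarithm at scale $\rho$ is
\[
\ell_\rho(x,y)=\int_0^\rho\zeta\Big(\frac{|x-y|}r\Big)\frac{\dd r}r\ge0 .
\]
It vanishes for $|x-y|\ge\rho$, and $\sigma(\ell_\rho(x,\cdot))\lesssim\rho^d$. The kernel $\log|x-y|+\ell_\rho(x,y)$ is smooth, and it is constant for $|x-y|\le\rho/2$.

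\medskip\noindent
A function $f$ is \emph{regular at $(a,s)$} if $\|f\circ I\|_{C^{4d}}\lesssim1$. A kernel $W$ is regular if $\|W(I\cdot,I\cdot)\|_{C^{8d}}\lesssim1$. With $\Lambda=\Lambda(a,s)$, one then has
\begin{equation}\label{reg}
|\nu(f)|\lesssim\Lambda,\qquad Q(W)=-{\textstyle\sum_j}W(x_j,x_j)+O(\Lambda^2).
\end{equation}
Products of regular functions are regular. By \eqref{inv} and the chain rule, $f$ is regular in the following two cases.
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item $|\nabla^kf|\le C_{k,l}\,s^{-k}|w|^{-l}$ for all $k,l$.
\item $f$ is a smooth function of $w/|w|^2$ on the closed unit ball, with bounded derivatives. Examples are $\log|w-w_0|-\log|w|$ and $(w-w_0)/|w-w_0|^2$, once they are smoothly cut off near $w_0$. Their norms, and those of their derivatives in $w_0$, grow at most polynomially in $|w_0|$.
\end{enumerate}
In particular, $\m(e^{-c|w|})\lesssim n(s)+\Lambda$. The same bound holds for the number of points within $O(s)$ of $a$.

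\section{Interpolation in the scale; proof of Theorem~\ref{thm:repl}}\label{sec:interp}

In this section and the next, we take Propositions~\ref{prop:local} and~\ref{prop:stress} for granted.

\subsection{Exponential moments}

\begin{lemma}\label{lem:dyad}
Suppose that $|f(y)|\le A(\e+|y-b|)^{-1}$ on $\bS$, and that $|\nabla^kf(y)|\le A|y-b|^{-1-k}$ for $|y-b|\ge\e$ and $k\le4d$. Then $\|\nu(f)\|_{\Psi2}\lesssim A/\e$. If moreover $f=0$ for $|y-b|\le T\e$, with $T\ge1$, the bound improves by a factor $T^{-1}\log(2T)$.
\end{lemma}

\begin{proof}
Use a dyadic partition of unity in $|y-b|$. The central piece contributes $O\big(\frac A\e(1+\Lambda(b,\e))\big)$. The piece at distance $r$ is $A/r$ times a function which is regular at $(b,r\wedge1)$. Now sum the bounds of Proposition~\ref{prop:local}.
\end{proof}

The next lemma is needed only for negative powers.

\begin{lemma}\label{lem:weg}
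If $0<\alpha<d$, then $\bE\exp\big(\alpha\,\m(\ell_\e(a,\cdot))\big)\le C_\alpha$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda(a,\e)$ and $r=\delta\e$, for a small constant $\delta$. Since $\m(\ell_\e-\ell_r)\le C_\delta(1+\Lambda)$, by H\"older's inequality it suffices to prove the bound for $\ell_r$.

Away from $x$, one has $\Delta_y\log|y-x|=(d-2)|y-x|^{-2}-\frac{d-1}2$, and the singular part at $x$ is non-negative. Hence $-\Delta_y\ell_\e(x,y)\ge-C\e^{-2}\1_{|x-y|\le\e}$. For $|y-a|\le\e$, the function $x\mapsto\e^2\Delta_y\big(\log|y-x|+\ell_\e(x,y)\big)$ is regular at $(a,\e)$ and has mean zero. Therefore
\[
\Delta_y{\textstyle\sum_{j\ne i}}\log|y-x_j|\ge-C\e^{-2}(1+\Lambda),\qquad|y-a|\le\e .
\]

Let $p$ be the density \eqref{gas}. Take a configuration $X$ and a set $J$ of indices with $|x_i-a|\le r$ for $i\in J$. Let $X'$ be obtained by replacing each $x_i$, $i\in J$, by an independent uniform point in the cap of radius $r$ around it. Moving one point changes $\Lambda$ by at most $2$, and $|J|\lesssim1+\Lambda(X')$. We apply the sub-mean inequality to one point at a time, and then Jensen's inequality. This gives
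\[
p(X)\le\bE_{X'}\big[p(X')\,e^{C\delta^2|J|(1+\Lambda(X'))}\big].
\]
Let $f=e^{\alpha\ell_r(a,\cdot)}-1$. Since $\alpha<d$, the average of $f$ over the cap of radius $r$ around $y$ is at most $C\1_{|y-a|\le2r}$. Multiply the last display by $\prod_{i\in J}f(x_i)$, integrate, and sum over $J$. We obtain
\[
\bE\prod_j\big(1+f(x_j)\big)\le\bE\big(1+Ce^{C\delta^2(1+\Lambda)}\big)^{C(1+\Lambda)} .
\]
By Proposition~\ref{prop:local}, the right side is bounded if $\delta$ is small.
\end{proof}

\begin{lemma}\label{lem:exp}
If $H$ is smooth, or if $H$ is admissible and $\gamma>-d$, then $0\le\log\bE e^{\gamma V_\tau(a)}\lesssim\log^4(2n(\tau))$.
\end{lemma}

\begin{proof}
The lower bound is Jensen's inequality. Put $D_\tau(a)=-\tau\partial_\tau h(a_\tau)=\tau\partial_\tau V_\tau(a)$. In the coordinate $w$ at $(a,\tau)$, one has $D_\tau(a)=-\nu(\langle a,w\rangle/|w|^2)$, so that $|D_\tau(a)|\lesssim\Lambda(a,\tau)$. It follows that $\|h(a_s)-h(a_\tau)\|_{\Psi2}\lesssim\log^2(2n(\tau))$.

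If $H$ is smooth, $\|\nu(\varphi_a)\|_{\Psi2}\lesssim1$ by Lemma~\ref{lem:dyad}. If $H$ is admissible, the same argument gives $-\m(\ell_\e(a,\cdot))-Z\le\nu(\varphi_a)\le Z$ with $\|Z\|_{\Psi2}\lesssim1$. We conclude by Lemma~\ref{lem:weg} and H\"older's inequality.
\end{proof}

\subsection{Loop equation}
Fix $\tau\in[s,1]$. For $a\in\bS$, define a vector field and a derivation by
\[
\psi_a(y)=\frac2{2-\tau}P_{a_\tau}(y)\big(a-\langle a,y\rangle y\big),\qquad\mathcal D_a=-\frac1{\beta N}\sum_j\psi_a(x_j)\cdot\nabla_{x_j}.
\]
By Appendix~\ref{A:sphere}, $u_a:=\dv\psi_a=\tau\partial_\tau P_{a_\tau}$. Hence $D_\tau(a)=\nu(Gu_a)$. Let $c_\tau(a,b)=-\frac12\tau\partial_\tau\Sigma_\tau(a,b)$. The next lemma is an approximate Gaussian integration by parts.

\begin{lemma}\label{lem:loop}
There are functions $\R(a)$ and $\R'(a,b)$ of the gas such that, for every smooth $\Theta:\bS^N\to\bR$,
\begin{equation}\label{loop}
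\bE[\Theta D_\tau(a)]=\bE[\mathcal D_a\Theta+\Theta\R(a)],\qquad\mathcal D_aV_\tau(b)=c_\tau(a,b)+\R'(a,b).
\end{equation}
They satisfy $\|\R(a)\|_{\Psi1}+\|\R'(a,b)\|_{\Psi1}\lesssim n(\tau)^{-c}$. This holds for all $a,b$ if $H$ is smooth, and for $a=b$ if $H$ is admissible.
\end{lemma}

\begin{proof}
Since $\int K_{\psi_a}(x,y)\sigma(\dd y)=Gu_a(x)$, one has $\sum_{i\ne j}K_{\psi_a}(x_i,x_j)=2N\nu(Gu_a)+Q(K_{\psi_a})$. Integrating by parts in \eqref{gas} gives the first identity, with
\[
\R(a)=-\frac{\nu(u_a)}{\beta N}-\frac{Q(K_{\psi_a})}{2N}.
\]
The function $\tau^du_a$ is regular at $(a,\tau)$ by (R2), so the first term is $O(\Lambda(a,\tau)/n(\tau))$. Next, $|\nabla^k\psi_a(y)|\lesssim\tau^d(\tau+|y-a|)^{1-2d-k}$. A dyadic partition of unity gives
\begin{equation}\label{psij}
\psi_a={\textstyle\sum_{j\ge0}}\,2^{-jd}\tau_j^{-d}\psi^j,\qquad\tau_j=2^j\tau\le1,
\end{equation}
where $\psi^j$ satisfies the hypotheses of Proposition~\ref{prop:stress} at scale $\tau_j$. The bound on $\R$ follows.

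Let $f_b=\log|\cdot-b_s|-\log|\cdot-b_\tau|$. It equals $G(P_{b_\tau}-P_{b_s})$ up to a constant, and $V_\tau(b)=\nu(f_b+\varphi_b)$. Differentiating \eqref{Sigma}, and using that a reflection exchanges $a$ and $b$, we find $c_\tau(a,b)=\beta^{-1}\sigma(u_af_b)$. This gives the second identity, with
\[
\R'(a,b)=\frac{\sigma(u_a\varphi_b)}\beta-\frac{\nu\big(\psi_a\cdot\nabla(f_b+\varphi_b)\big)}{\beta N}.
\]
The first term is $O(\e/\tau)$, because $|u_a|\lesssim P_{a_\tau}$, $|\varphi_b(y)|\lesssim\e/|y-b|$ and $d\ge2$. For the second term, use \eqref{psij} and split $\psi^j\cdot\nabla(f_b+\varphi_b)$ with the cutoff $\zeta(|y-b|/\tau_j)$. The part away from $b$ is regular at $(a,\tau_j)$. The part near $b$ satisfies the hypotheses of Lemma~\ref{lem:dyad} with $A\lesssim\tau_j$. In the admissible case, we use here that $\psi_a(a)=0$. Hence the second term has norm $O\big((\e/\tau)^{d-1}\big)$.
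\end{proof}

\subsection{Interpolation}
We first prove part (a). Let $U=V_\tau+Y_\tau$ and $\mathcal J(\tau)=\bE\Phi(\log\int e^{\gamma U}\dd\lambda)$. Let $q=e^{\gamma U}/\int e^{\gamma U}\dd\lambda$, and let $\pi=q\lambda$ be the Gibbs measure. We abbreviate by $\Phi',\Phi''$ the derivatives of $\Phi$ at $\log\int e^{\gamma U}\dd\lambda$. For a kernel $K$, put
\[
[K]=\Phi'\int K(a,a)\,\pi(\dd a)+(\Phi''-\Phi')\iint K(a,b)\,\pi(\dd a)\pi(\dd b).
\]
We differentiate in $\tau$, using the Gaussian interpolation formula for the dependence on the covariance of $Y_\tau$:
\[
\tau\mathcal J'(\tau)=\gamma\int\bE\big[\Phi'q(a)D_\tau(a)\big]\lambda(\dd a)-\gamma^2\bE[c_\tau].
\]
Conditionally on $Y_\tau$, apply \eqref{loop} to $\Theta=\Phi'q(a)$. One has
\[
\mathcal D_a\Theta=\gamma q(a)\Big(\Phi'\,\mathcal D_aV_\tau(a)+(\Phi''-\Phi')\int\mathcal D_aV_\tau(b)\,\pi(\dd b)\Big).
\]
The terms containing $c_\tau$ cancel exactly, and we are left with
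\[
\tau\mathcal J'(\tau)=\gamma^2\bE[\R']+\gamma\bE\Big(\Phi'\int\R\,\dd\pi\Big).
\]

It remains to bound the errors at points sampled from $\pi$. Let $\mathcal E(a,b)=|\R(a)|+|\R'(a,a)|+|\R'(a,b)|$. By Lemma~\ref{lem:loop}, there is $t\asymp n(\tau)^c$ such that $\bE e^{3t\mathcal E(a,b)}\le2$ for all $a,b$. Let $\pi_0\propto e^{\gamma Y_\tau}\lambda$ be the Gibbs measure of the Gaussian field alone. Two applications of Jensen's inequality give
\[
t\iint\mathcal E\,\dd\pi\dd\pi\le\log\iint e^{t\mathcal E(a,b)+\gamma V_\tau(a)+\gamma V_\tau(b)}\pi_0(\dd a)\pi_0(\dd b)-2\gamma\int V_\tau\,\dd\pi_0 .
\]
The point is that $\pi_0$ is independent of the gas. When we average over the gas, the last term vanishes. By Jensen's and H\"older's inequalities and Lemma~\ref{lem:exp}, the first term on the right contributes $O(\log^4(2n(\tau)))$. Therefore
\[
|\tau\mathcal J'(\tau)|\lesssim\big(\|\Phi'\|_\infty+\|\Phi''\|_\infty\big)\,n(\tau)^{-c}\log^4(2n(\tau)).
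\]
Integrating from $\tau$ to $1$ proves (a), with a smaller $c$.

\medskip

For (b), apply \eqref{loop} to $\Theta=e^{\gamma V_\tau(a)}$. In the admissible case, $\Theta$ may be singular at $x_j=a$. The integration by parts is still valid, since $\psi_a(a)=0$ makes the flux through a small sphere of radius $r$ around $a$ of size $O(r^{d+\min(\gamma,0)})$. Let $\widetilde\bE$ be the expectation tilted by $\Theta$. Then
\[
\tau\partial_\tau\log\bE e^{\gamma V_\tau(a)}=\gamma^2c_\tau(a,a)+\widetilde\bE\big[\gamma^2\R'(a,a)+\gamma\R(a)\big].
\]
Since $\bE\Theta\ge1$, one has $t\,\widetilde\bE\mathcal E(a,a)\le\log\bE e^{t\mathcal E(a,a)+\gamma V_\tau(a)}$. We use H\"older's inequality, with an exponent on $\Theta$ so close to $1$ that Lemma~\ref{lem:exp} still applies. For a suitable $t\asymp n(\tau)^c$, the right side is again $O(\log^4(2n(\tau)))$. Integrating in $\tau$ proves (b). \qed

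\section{The maximum and the chaos}\label{sec:main}

We will compare $h$ with the following fields. For $\delta\in(0,1]$, let
\[
H^-_\delta(a)=h(a_{\delta\e}),\qquad H^+_\delta(a)=\nu\big(\log|\cdot-a|+\ell_{\delta\e}(a,\cdot)\big).
\]
With $s=\e$, they are smooth for each fixed $\delta$, and they are admissible uniformly in $\delta$. Since $\ell_{\delta\e}\ge0$ and $h(z)=\sigma(hP_z)$, for all $a\in\bS$ and $\gamma\in\bR$,
\begin{equation}\label{sand}
h(a)\le H_\delta^+(a)+C\delta^d,\qquad e^{\gamma H^-_\delta(a)}\le\int e^{\gamma h(b)}P_{a_{\delta\e}}(b)\,\sigma(\dd b).
\end{equation}
The kernel $P_{a_{\delta\e}}(b)$ is symmetric in $(a,b)$ and has integral one.

\subsection{Proof of Theorem~\ref{thm:max}}
Fix $\hg>1$ and put $F(H)=\log\big(N\int e^{\gamma H}\dd\sigma\big)-\gamma m_N$. We claim that $F(H)$ is tight for every smooth field with $s=\e$.

By Fact~\ref{fact:GMC}(b), $F(Y_\e)$ is tight. Next, $F(V_\e+Y_\e)-F(Y_\e)=\log\int e^{\gamma V_\e}\dd\pi_0$, where $\pi_0$ is independent of the gas. By Jensen's inequality and Lemma~\ref{lem:exp}, the exponentials of this variable and of its opposite have bounded expectations. Thus $F(V_\e+Y_\e)$ is tight. Finally, apply Theorem~\ref{thm:repl}(a) with $\tau=\e$ to a translate of $t\mapsto1-\zeta(|t|/T)$. For $T\ge1$,
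\[
\bP\big[|F(H)|>T\big]\le\bP\big[|F(V_\e+Y_\e)|>T/2\big]+C/T .
\]
This proves the claim.

By \eqref{sand}, $F(H_1^-)\le F(h)\le F(H_1^+)+C$. Hence $F(h)$ is tight, which is the second assertion of the theorem. Using it for $\gamma$ and $2\gamma$, we get the lower bound on the maximum from
\[
\gamma\max_{\bS}h\ge\log\int e^{2\gamma h}\dd\sigma-\log\int e^{\gamma h}\dd\sigma .
\]

For the upper bound, let $\widehat H=(1-\e^2\Delta)^dH_1^+$. On a kernel which depends only on $|y-a|$, the Laplacians in $a$ and in $y$ agree. It follows that $\widehat H$ is again a smooth field. The operator $(1-\e^2\Delta)^{-d}$ is the average of the heat semigroup at time $t\e^2$, where $t$ has the Gamma law of parameter $d$. Its kernel is therefore a probability density bounded by $CN$. By \eqref{sand} and Jensen's inequality,
\[
e^{\gamma h(a)}\lesssim e^{\gamma H_1^+(a)}\lesssim N\int e^{\gamma\widehat H}\dd\sigma,\qquad a\in\bS .
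\]
Hence $\gamma(\max_{\bS}h-m_N)\le F(\widehat H)+C$. \qed

\subsection{A law of large numbers for $\beta\le2$}
Consider the following property of the gas. For every $T>0$, every sequence of continuous functions $v_N:[0,2]\to[-T,T]$ which vanish beyond $T\e$, every bounded Lipschitz $\Theta:\bR\to\bR$ and every $f\in C(\bS)$,
\begin{equation}\label{LLN}
\lim_{N\to\infty}\Var\Big(\int f(a)\,\Theta\big(\nu(v_N(|\cdot-a|))\big)\,\sigma(\dd a)\Big)=0 .\tag{L}
\end{equation}

\begin{proposition}\label{prop:LLN}
Property \eqref{LLN} holds if $\beta\le2$.
\end{proposition}

\begin{proof}
Let $\Pi_i$ be the conditional expectation given $(x_j)_{j\ne i}$, and let $\mathcal A=\sum_i(1-\Pi_i)$. We show that $\Var F\le\langle\mathcal AF,F\rangle$ for bounded symmetric functions $F$. This suffices, because the integral in \eqref{LLN} changes by $O(1/N)$ when one point moves, so that its variance is $O(1/N)$.

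One has
\[
\|\mathcal AF\|^2=\langle\mathcal AF,F\rangle+{\textstyle\sum_{i\ne j}}\langle F-\Pi_iF,F-\Pi_jF\rangle .
\]
We claim that each term of the last sum is non-negative. Condition on $x_3,\dots,x_N$, and subtract from $F$ its conditional mean. By symmetry, $\Pi_2F=\phi(x_1)=:\phi_1$ and $\Pi_1F=\phi(x_2)=:\phi_2$ for one centered function $\phi$. Under the conditional law,
\[
\bE[(F-\phi_1)(F-\phi_2)]=\bE[(F-\phi_1-\phi_2)^2]-\bE[\phi_1\phi_2].
\]
The pair $(x_1,x_2)$ has a density of the form $|x-y|^\beta p(x)p(y)$. Choose $t\in\bR$ with $\sigma((\phi-t)p)=0$. For $\beta\le2$, the kernel $|x-y|^\beta$ is conditionally negative definite \cite{Sch}. Hence
\[
0\ge\bE[(\phi_1-t)(\phi_2-t)]=\bE[\phi_1\phi_2]+t^2 .
\]
This proves the claim. Thus $\mathcal A^2\ge\mathcal A$ on symmetric functions, where $\mathcal A$ therefore has no spectrum in $(0,1)$. Its kernel consists of the constants, since the density \eqref{gas} is positive almost everywhere.
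\end{proof}

\subsection{Proof of Theorem~\ref{thm:GMC}}
It suffices to prove the convergence of the Laplace functional at a continuous function $f>0$. We use Theorem~\ref{thm:repl} with $\lambda=f\sigma$ and $\Phi(t)=\exp(-Ae^t)$. The derivatives of $\Phi$ are bounded uniformly in $A>0$.

For (i), take $\varphi=0$ and $\tau=s$. Then $V_\tau=0$ and $n(\tau)\to\infty$, so the result follows from Theorem~\ref{thm:repl} and Fact~\ref{fact:GMC}(a). We now prove (ii), assuming only \eqref{LLN}.

\medskip
\paragraph{\bf Smooth fields}
Let $H$ be smooth with $s=\e$, and let $\mu_N^H=\vartheta(\e)e^{\gamma H}\sigma/\bE e^{\gamma H}$. Fix $R\ge1$, let $\tau=R\e$, and put
\[
\omega_N=\frac{e^{\gamma V_\tau}}{\bE e^{\gamma V_\tau}},\qquad M_N=\vartheta(\e)\frac{e^{\gamma Y_\tau}}{\bE e^{\gamma Y_\tau}}\,\sigma .
\]
These two objects are independent, and $M_N\to\mu^{\hg}$ in law by Fact~\ref{fact:GMC}(a). Theorem~\ref{thm:repl} gives
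\begin{equation}\label{hyb}
\bE e^{-\mu_N^H(f)}=\bE e^{-M_N(f\omega_N)}+O(R^{-c}).
\end{equation}

We claim that $M_N(f\omega_N)-M_N(f)\to0$ in probability. One has $V_\tau(a)=\nu(v_a)$, where $v_a$ satisfies \eqref{adm} with constants depending on $R$. By Lemma~\ref{lem:dyad}, cutting $v_a$ off at distance $T\e$ changes $V_\tau(a)$ by a variable which is small when $T$ is large. Moreover, $e^{\gamma V_\tau(a)}$ is bounded in $L^2$. Hence, for every $\eta>0$, there is a field $\widetilde\omega_N$ with $\bE|\omega_N(a)-\widetilde\omega_N(a)|\le\eta$ which is a bounded multiple of an observable as in \eqref{LLN}. Given $M_N$, replacing $\omega_N-1$ by $\widetilde\omega_N-\bE\widetilde\omega_N$ costs at most $2\eta M_N(f)$ in $L^1$. It therefore suffices to show that the conditional variance
\begin{equation}\label{cvar}
\iint f(a)f(b)K_N(a,b)\,M_N(\dd a)M_N(\dd b)
\end{equation}
tends to $0$ in probability, where $K_N$ is the covariance of $\widetilde\omega_N$.

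By rotation invariance, $K_N(a,b)=\sum_lk_{N,l}Z_l(\langle a,b\rangle)$, where $Z_l$ are the Gegenbauer polynomials with $Z_l(1)=1$. Here $k_{N,l}\ge0$ and $\sum_lk_{N,l}$ is bounded. Property \eqref{LLN} says that $k_{N,l}\to0$ for each $l$. Since $d\ge2$, $Z_l\to0$ locally uniformly on $(-1,1)$ as $l\to\infty$. Thus $K_N$ is bounded, and it tends to $0$ locally uniformly outside $\{a=\pm b\}$. The limit $\mu^{\hg}$ has no atoms, so $\mu^{\hg}\otimes\mu^{\hg}$ does not charge this set. Hence \eqref{cvar} tends to $0$ in probability, which proves the claim.

Letting $N\to\infty$ and then $R\to\infty$ in \eqref{hyb}, we conclude that $\mu_N^H\to\mu^{\hg}$ in law.

\medskip
\paragraph{\bf Removing the regularization}
Let $e^\pm_\delta=\bE e^{\gamma H_\delta^\pm(a)}/\bE e^{\gamma h(a)}$. We first check that
\begin{equation}\label{ratio}
\lim_{\delta\to0}\limsup_{N\to\infty}|e_\delta^\pm-1|=0 .
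\end{equation}
Write $H_\delta^\pm(a)-h(a)=\nu(v)$. The part of $v$ within $2\e$ of $a$ tends to $0$ in $L^1(N\sigma)$ as $\delta\to0$. The rest satisfies \eqref{adm} with constants $O(\delta)$. Thus $H_\delta^\pm(a)-h(a)\to0$ in $L^1$, uniformly in $N$. For fixed $R$ and $\tau=R\e$, the corresponding variables $e^{\gamma V_\tau(a)}$ are uniformly integrable by Lemma~\ref{lem:exp}, because $\gamma>-d$. Hence the ratio of their expectations tends to $1$. By Theorem~\ref{thm:repl}(b), this ratio is $e^\pm_\delta e^{O(R^{-c})}$, uniformly in $\delta$. Letting $R\to\infty$ proves \eqref{ratio}.

Let $\mu_N$ be the measure in (ii), and let $\mu_N^\pm$ be the measures associated with $H_\delta^\pm$. By \eqref{sand} and the continuity of $f>0$,
\[
\mu_N(f)\ge(1-o(1))\,e_\delta^-\,\mu_N^-(f),
\]
where the $o(1)$ is deterministic. If $\gamma\ge0$, one also has $\mu_N(f)\le e^{C\delta^d}e_\delta^+\mu_N^+(f)$. If $\gamma<0$, then $\mu_N(f)$ and $\mu_N^-(f)$ both have expectation $\sigma(f)$, so the lower bound alone gives
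\[
\bE|\mu_N(f)-\mu_N^-(f)|\le2\big(|1-e_\delta^-|+o(1)\big)\sigma(f).
\]
In both cases, (ii) follows from \eqref{ratio} and the convergence of $\mu_N^\pm$. \qed

\section{Local law; proof of Proposition~\ref{prop:local}}\label{sec:local}

We remove a small fraction of the points near $a$ and put them back with a slightly biased density. Removing points lowers the energy at high frequencies, and the bias tests the potential. This leads to a closed inequality for $\Lambda$ (Lemma~\ref{lem:self}), which we iterate from the largest scale downward.

\subsection{Random moves}

\begin{lemma}\label{lem:move}
Let $k$ be a Markov kernel on $\bS$ such that $\sigma k=\varrho\sigma$, with $\log\varrho$ bounded. Let $W=(k\otimes k)g-g$. Then
\[
\bE\exp\Big(-\frac\beta2\sum_{i\ne j}W(x_i,x_j)-\m(k\log\varrho)\Big)\le1 .
\]
If $\varrho=1$, then $\sum_{i\ne j}W(x_i,x_j)=Q(W)$.
\end{lemma}

\begin{proof}
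Let $p$ be the density \eqref{gas}. Let $X'$ be obtained from $X$ by moving the points independently according to $k$. Then $\bE\big[p(X')p(X)^{-1}\prod_j\varrho(x_j')^{-1}\big]=1$. Apply Jensen's inequality conditionally on $X$. If $\varrho=1$, then $W$ has mean zero in each variable, which gives the last claim.
\end{proof}

For $s\in[\e,1]$ and $\delta\in(0,1]$, define two non-negative kernels on $\bR^{d+1}$ by
\begin{equation}\label{Gam}
\Gamma(x,y)=\int_0^{\delta s}\min\Big(\frac r\e,1\Big)e^{-|x-y|^2/r^2}\frac{\dd r}r,\qquad\Gamma_0(x,y)=\int_0^{\delta s}\Big(1-\frac r\e\Big)_+e^{-|x-y|^2/r^2}\frac{\dd r}r .
\end{equation}
The kernel $\Gamma$ is continuous and positive definite, with $\Gamma(x,x)\lesssim\log(2n(s))$. For $x\in\bS$, one has $\sigma(\Gamma_0(x,\cdot))\lesssim\e^d$. We need the following form of G\aa rding's inequality.

\begin{lemma}\label{lem:gard}
Let $\kappa$ be a smooth kernel on $\bR^{d+1}$ which vanishes for $x=y$ and for $|x-y|\ge s$, with $|\nabla^k\kappa|\le C_ks^{-k}$. Then every finite signed measure $\lambda$ satisfies $|\lambda^{\otimes2}(\kappa\Gamma)|\le C\delta\,\lambda^{\otimes2}(\Gamma)$, where $C$ does not depend on $\delta$.
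\end{lemma}

\begin{proof}
By scaling, take $s=1$. Up to a constant, the Fourier transform of $\Gamma$ is
\[
\widehat\Gamma(\xi)=\int_0^\delta\min(r/\e,1)\,r^{d}e^{-r^2|\xi|^2/4}\dd r .
\]
One has $r^2|\xi|e^{-r^2|\xi|^2/4}\lesssim\min(r,|\xi|^{-1})e^{-r^2|\xi|^2/16}$. The substitution $r\to2r$ then gives
\[
|\nabla\widehat\Gamma(\xi)|\lesssim\min(\delta,|\xi|^{-1})\,\widehat\Gamma(\xi),\qquad\text{and hence}\qquad\widehat\Gamma(\xi+\xi')\lesssim(1+|\xi'|)^C\,\widehat\Gamma(\xi).
\]
Let $\|\lambda\|^2=\int|\hat\lambda|^2\widehat\Gamma$. The first bound shows that the kernel $(x-y)_i\Gamma$ defines a form of norm $O(\delta)$ for $\|\cdot\|$. The second bound and Plancherel's formula show that, for a fixed $\phi\in C_c^\infty$,
\[
\|e^{\mathrm i\langle\xi',\cdot\rangle}\lambda\|\lesssim(1+|\xi'|)^C\|\lambda\|,\qquad\int\|\phi(\cdot-v)\lambda\|^2\dd v\lesssim\|\lambda\|^2 .
\]
By Taylor's formula, $\kappa=\sum_i(x-y)_i\kappa_i$, where the $\kappa_i$ have bounded derivatives and vanish for $|x-y|\ge2$. Take a smooth $\phi_0$ of integral one supported in the unit ball, and take $\phi=1$ on the ball of radius $3$. Then
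\[
\kappa_i(x,y)=\int\big[\kappa_i(x,y)\phi_0(x-v)\big]\,\phi(x-v)\phi(y-v)\,\dd v .
\]
The Fourier transform of the bracket in $(x,y)$ decays rapidly, uniformly in $v$. Expand the bracket and apply the three bounds above.
\end{proof}

\subsection{A closed inequality}
An \emph{atom at $(a,s)$} is a function $u$ supported in $\{|y-a|\le2s\}$, with $|u|\le s^{-d}$ and $\sigma(u)=0$. Note that $\|Gu\|_\infty\lesssim1$.

\begin{lemma}\label{lem:self}
There is $c_1>0$ with the following property. Let $s\in[\e,1]$, $n=n(s)$ and $\Lambda=\Lambda(a,s)$. For every atom $u$ at $(a,s)$ and every $0<t\le c_1n$, there is a random variable $Z\ge0$ with $\bE e^Z\le3$ such that
\[
|\nu(Gu)|\lesssim t+\log(2n)+\frac{\Lambda^2}n+\frac Zt\qquad\text{on the event }\{\Lambda\le c_1n\}.
\]
\end{lemma}

\begin{proof}
Let $\chi_0\in(0,1]$ be a fixed smooth function of $w\in\bR^{d+1}$, equal to $1$ for $|w|\le4$ and to $e^{-|w|}$ for $|w|\ge5$. Let $\chi=\theta\chi_0$, where $\theta$ is determined by $N\sigma(\chi)=t$. If $c_1$ is small, then $\theta\asymp t/n$ and $\theta\le\frac12$. We work on the event $\{\Lambda\le c_1n\}$, where
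\[
\m(\chi)\asymp t,\qquad\theta\,\m(\chi_0^{1/2})\lesssim t,\qquad\theta\Lambda\lesssim t .
\]
Let $p=\chi_0/\sigma(\chi_0)$. After multiplying $u$ by a small constant, $|u|\le p$. Consider the Markov kernels
\[
k^0_x=(1-\chi(x))\delta_x+\chi(x)p\sigma,\qquad k_x=k_x^0+\chi(x)u\sigma ,
\]
and let $W^0,W$ be the associated kernels of Lemma~\ref{lem:move}. One has $\sigma k^0=\sigma$ and $\varrho=1+\sigma(\chi)u\ge\frac12$. Thus $k\log\varrho\lesssim\chi$, and $\m(k\log\varrho)\lesssim t$. Expanding in $u$,
\[
{\textstyle\sum_{i\ne j}}W(x_i,x_j)=Q(W^0)+2\m(\chi)\,\nu(k^0Gu)+O(t^2+t).
\]
Moreover,
\[
k^0Gu=(1-\theta)Gu+\theta\big[(1-\chi_0)Gu+\chi_0\,\sigma(pGu)\big].
\]
The bracket is regular by (R2), because $u$ has mean zero and is supported in $\{|w|\le3\}$. Hence $\nu(k^0Gu)=(1-\theta)\nu(Gu)+O(t)$. Apply Lemma~\ref{lem:move} to $u$ and $-u$, and let $Z$ be the largest of $0$ and the two exponents. The result follows once we show that
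\begin{equation}\label{QW0}
Q(W^0)\le C\big(\theta\Lambda^2+t\log(2n)\big).
\end{equation}

Write $-\log(|x-y|/s)=\Gamma_0+\Gamma+L$, where $\delta$ is a small constant chosen below. Then $L$ is a fixed smooth function of $w(x)-w(y)$. At infinity, it differs from $-\log|w(x)-w(y)|$ by a function with Gaussian decay. Let
\[
\mathsf a(x,y)=1-(1-\chi(x))(1-\chi(y)),\qquad v(y)=-\int\log(|x-y|/s)\,p(x)\,\sigma(\dd x).
\]
A direct computation gives $W^0=W_1-\mathsf a\Gamma_0-\mathsf a\Gamma$, where
\[
W_1=\chi(x)\big(v(y)-L\big)+\chi(y)\big(v(x)-L\big)+\chi(x)\chi(y)\big(L-v(x)-v(y)+\sigma(pv)\big).
\]

By (R2), the kernel $\chi_0(x)\big(L(x,y)+\log|w(y)|\big)$ is regular, and so is the integral of $L(x,y)+\log|w(y)|$ against $p(x)\sigma(\dd x)$. The convolution of $p$ with $\Gamma_0+\Gamma$ satisfies (R1), because convolution commutes with infinitesimal rotations. Hence $v+\log|w|$ is regular, and so is $W_1/\theta$. Since $|W_1(x,x)|\lesssim\theta\chi_0(x)^{1/2}$, \eqref{reg} gives $|Q(W_1)|\lesssim\theta\Lambda^2+t$.

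The kernel $\mathsf a\Gamma_0$ is non-negative, and $\chi(y)\le\chi(x)e^{C|x-y|/s}$. Therefore
\[
Q(\mathsf a\Gamma_0)\ge-2N\,(\m\otimes\sigma)(\mathsf a\Gamma_0)\ge-Ct .
\]

Finally, let $\mathsf b(x)=\mathsf a(x,x)^{1/2}$ and
\[
\kappa(x,y)=\Big(\frac{\mathsf a(x,y)}{\mathsf b(x)\mathsf b(y)}-1\Big)\zeta\Big(\frac{|x-y|}s\Big).
\]
The derivatives of $\log\chi_0$ in $w$ are bounded, so $\kappa$ satisfies the hypotheses of Lemma~\ref{lem:gard} uniformly in $\theta$. We apply that lemma to $\lambda=\mathsf b\nu$ and fix $\delta$ with $C\delta\le1$. Then the kernel $\mathsf b(x)\mathsf b(y)(1+\kappa)\Gamma$ has a non-negative integral against $\nu^{\otimes2}$. It differs from $\mathsf a\Gamma$ by a kernel supported in $\{|x-y|\ge s/2\}$, which is $\theta$ times a regular kernel by (R1). Removing the diagonal,
\[
Q(\mathsf a\Gamma)\ge-C\theta\Lambda^2-Ct\log(2n).
\]
This proves \eqref{QW0}.
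\end{proof}

\subsection{Iteration}
Fix $a$. Put $\Lambda_k=\Lambda(a,2^{-k})$ and $n_k=n(2^{-k})$, for the indices $k\ge0$ with $n_k\ge1$. We use three deterministic bounds, which are proved in Appendix~\ref{A:sphere}:
\begin{gather}
\Lambda(a,s)\asymp\Lambda(a,s')\ \text{ if }s\asymp s',\qquad\qquad\Lambda_k\lesssim n_j+\Lambda_j\ \text{ if }j\le k,\label{det1}\\
\Lambda_k\lesssim\sum_{j\le k}2^{-(k-j)d}\int|\nu(Gu)|\,\varpi_{k,j}(\dd u).\label{det2}
\end{gather}
Here $\varpi_{k,j}$ is a deterministic probability measure on a countable set of atoms at $(a,2^{-j})$.

We start at the largest scale. Take $s=\delta=1$ in \eqref{Gam}. Up to a constant, $g-\Gamma_0-\Gamma=\int_1^\infty(e^{-|x-y|^2/r^2}-1)\frac{\dd r}r$, and this kernel is positive definite on measures of total mass zero. Moreover $\widehat\Gamma(\xi)\gtrsim(1+|\xi|)^{-d-2}$. Hence
\[
{\textstyle\sum_{i\ne j}}g(x_i,x_j)=Q(g)\ge\nu^{\otimes2}(\Gamma)-CN\log N\ge c\Lambda_0^2-CN\log N .
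\]
By Jensen's inequality, $\int e^{-\beta Q(g)/2}\dd\sigma^{\otimes N}\ge1$. Therefore, for every fixed $c_0>0$,
\begin{equation}\label{top}
\bP[\Lambda_0>c_0N]\lesssim e^{-cN^2}.
\end{equation}

Let $c_0,\eta$ be small constants and let $C_0$ be a large one. Suppose first that $C_0\log(2n_k)\le y\le c_0n_k$, and put $y_j=2^{k-j}y$ for $j\le k$. Then $\frac{C_0}d\log(2n_j)\le y_j\le c_0n_j$. Assume that $\Lambda_k>y$ and $\Lambda_0\le c_0N$, and let $i$ be the first index with $\Lambda_i>y_i$. By \eqref{det1}, $\Lambda_j\le Cc_0n_j\le c_1n_j$ for all $j\le i$. We insert Lemma~\ref{lem:self}, with $t=\eta y_j$, into \eqref{det2}:
\[
\Lambda_i\le C\sum_{j\le i}2^{-(i-j)d}\Big(\eta y_j+\frac{y_j}{C_0}+c_0\Lambda_j+\frac{Z_{i,j}}{\eta y_j}\Big).
\]
Here $Z_{i,j}=\int Z\,\dd\varpi_{i,j}$ satisfies $\bE e^{Z_{i,j}}\le3$, and $C$ does not depend on $\eta,c_0,C_0$. Since $d\ge2$, one has $\sum_{j\le i}2^{-(i-j)d}y_j\le2y_i$. If $Z_{i,j}\le\eta^2y_j^2$ for all $j\le i$, we obtain $\Lambda_i\le C(\eta+C_0^{-1}+c_0)\Lambda_i$. For a suitable choice of the constants, this is a contradiction. Together with \eqref{top}, this shows that
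\begin{equation}\label{tail}
\bP[\Lambda_k>y]\lesssim e^{-cN^2}+\sum_{j\le i\le k}e^{-\eta^24^{k-j}y^2}\lesssim e^{-cy^2}.
\end{equation}

Suppose now that $c_0n_k<y\le c_0N$ and that $y$ exceeds a large constant. Let $j<k$ be the largest index with $y\le c_0n_j$. Then $n_j\asymp y$, so \eqref{tail} applies to $\Lambda_j$, and \eqref{det1} gives $\bP[\Lambda_k>Cy]\lesssim e^{-cy^2}$. For $y>c_0N$, this bound is trivial because $\Lambda_k\le2N$. It therefore holds for all $y\ge C\log(2n_k)$, which proves Proposition~\ref{prop:local}. \qed

\section{Isotropy of the stress; proof of Proposition~\ref{prop:stress}}\label{sec:stress}

If a region carried a shear stress, a small shear would lower its energy by an amount proportional to its volume. We realize such a shear by a linear flow which preserves an ellipsoid, and we resample a thin layer around the ellipsoid. This costs much less than the volume, so Lemma~\ref{lem:move} shows that the stress is small.

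\subsection{Singular kernels}
Let $\rho\in[\e,1]$ and $E\subset\bS$, and let $E^\rho$ be the $2\rho$-neighborhood of $E$. A kernel $K$ has \emph{size $A$ on $E$} if it is supported in $\{x\in E,\ |x-y|\le2\rho\}$ and satisfies $|\nabla^kK|\lesssim A|x-y|^{-k}$ off the diagonal, for $k\le8d$.

\begin{lemma}\label{lem:CZ}
If $K$ has size $A$ on $E$, then $\|Q(K)\|_{\Psi1}\lesssim AN\sigma(E^\rho)$. Moreover, $\|\m(E)\|_{\Psi1}\lesssim N\sigma(E^\rho)$.
\end{lemma}

\begin{proof}
Decompose $K$ dyadically in $|x-y|$, down to the scale $\e$. Localize the piece at scale $r$ to $O(\sigma(E^\rho)r^{-d})$ caps of radius $r$. By \eqref{reg}, the cap centered at $b$ contributes $O(A\Lambda(b,r\wedge1)^2)$. For the last piece, where $|x-y|\le\e$, we just count points, and each cap contributes $O(A(1+\Lambda(b,\e))^2)$. By Proposition~\ref{prop:local}, the total has norm at most a constant times
\[
A\sigma(E^\rho){\textstyle\sum_r}\,r^{-d}\log^2(2n(r))\lesssim AN\sigma(E^\rho).
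\]
The second claim follows from the covering at scale $\e$.
\end{proof}

Let $n=n(s)$. By (R2), the kernel $K_\psi(x,y)\big(1-\zeta(|x-y|/\rho)\big)$ is $(s/\rho)^C$ times a regular kernel when $\rho\le s$, and it vanishes on the diagonal. Taking $\rho=s$ and using Lemma~\ref{lem:CZ} proves the proposition for bounded $n$. From now on, $n$ is large. We put
\[
\eta=n^{-c},\qquad r_0=\eta s,\qquad\rho=\eta^4s,
\]
where $c>0$ is small; in particular $\rho\ge\e$. Below, the exponent $C$ in $\eta^{-C}$ does not depend on $c$. For a matrix field $M$ on $\bS$, define
\[
\mathsf T(M)=Q\Big(\langle M(x)e,e\rangle\,\zeta\Big(\frac{|x-y|}\rho\Big)\Big),\qquad e=\frac{x-y}{|x-y|}.
\]

Let $M_\psi(x)$ be the traceless symmetric part of $\nabla\psi(x)$ on the tangent space, extended by $0$ in the normal direction. By Taylor's formula, and since $\langle e,x\rangle=|x-y|/2$, the kernel
\[
\Big(K_\psi(x,y)-\langle M_\psi(x)e,e\rangle-\tfrac1d\dv\psi(x)\Big)\zeta\Big(\frac{|x-y|}\rho\Big)
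\]
has size $\rho/s$ on a cap of radius $O(s)$. The kernel $\dv\psi(x)\,\zeta(|x-y|/\rho)$ is $\eta^{-C}$ times a regular kernel, and its diagonal term is $\m(\dv\psi)=\nu(\dv\psi)$. Hence
\begin{equation}\label{red}
\|Q(K_\psi)-\mathsf T(M_\psi)\|_{\Psi1}\lesssim\eta n+\eta^{-C}\log^2n .
\end{equation}

\subsection{Shearing an ellipsoid}
Fix $b\in\bS$. Near $b$, we use the radial volume-preserving chart $v\in T_b\bS\simeq\bR^d$. It is smooth, and its differential at $b$ is the identity. Let
\[
q(v)=|v|^2+v_2^2,\qquad Bv=(2v_2,-v_1,0,\dots,0),\qquad M_0=\tfrac12(B+B^{\mathsf t}).
\]
The flow $e^{tB}$ preserves $q$ and the volume. The matrix $M_0$ is traceless and non-zero. We extend $B$ and $M_0$ by $0$ in the direction $b$.

Let $\chi_1,\chi_2$ be smooth cutoffs with values in $[0,1]$ which are functions of $q$, such that
\begin{itemize}[leftmargin=*]
\item $\chi_1=1$ for $q\le r_0^2$, and $\chi_1=0$ for $q\ge(1+\eta^2)r_0^2$;
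\item $\chi_2=0$ for $q\le(1+2\eta^2)r_0^2$, and $\chi_2=1$ for $q\ge(1+3\eta^2)r_0^2$.
\end{itemize}
Outside the chart, $\chi_1=0$ and $\chi_2=1$. Then $\chi_3=1-\chi_1-\chi_2$ is supported in the layer $\mathcal L=\{r_0^2\le q\le(1+3\eta^2)r_0^2\}$. The thickness of this layer is of order $\rho/\eta$. Thus we can take $|\nabla^k\chi_i|\lesssim(\eta/\rho)^k$, and $\sigma(\mathcal L^\rho)\lesssim\eta^2r_0^d$.

\begin{lemma}\label{lem:cell}
$\|\mathsf T(\chi_1M_0)\|_{\Psi1}\lesssim\eta\,n(r_0)\log n+\eta^{-C}\log^2n$.
\end{lemma}

\begin{proof}
Call a random variable \emph{negligible} if its $\Psi1$ norm is $O(\eta^2n(r_0)\log n+\eta^{-C}\log^2n)$. Let $\mathsf S=e^{\pm\eta B}$ in the chart, and consider the Markov kernel
\[
k_x=\chi_1(x)\,\delta_{\mathsf Sx}+\chi_2(x)\,\delta_x+\chi_3(x)\,\frac{\chi_3\sigma}{\sigma(\chi_3)}.
\]
Since $\chi_1\circ\mathsf S=\chi_1$, one has $\sigma k=\sigma$. By Lemma~\ref{lem:move}, the negative part of $Q(W)$ has bounded $\Psi1$ norm. It therefore suffices to show that, for both signs,
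\begin{equation}\label{shear}
Q(W)\le\mp\eta\,\mathsf T(\chi_1M_0)+\text{negligible}.
\end{equation}

Write $g=\ell_\rho+L$. The supports of $\chi_1$ and $\chi_2$ are at distance more than $\rho$, so that
\[
W=\chi_1(x)\chi_1(y)\big(\ell_\rho(\mathsf Sx,\mathsf Sy)-\ell_\rho(x,y)\big)-\mathsf a\,\ell_\rho+W_2,\qquad\mathsf a=1-\chi_1\otimes\chi_1-\chi_2\otimes\chi_2 .
\]
Here $W_2$ is the sum of $(k\otimes k)L-L$ and of the terms of $(k\otimes k)\ell_\rho$ in which at least one point is resampled.

The kernel $W_2$ is $\eta^{-C}$ times a kernel which is regular at $(b,s)$. Indeed, all its ingredients are smooth at scale $\rho$, and the terms coming from $\ell_\rho$ are supported near $b$. For the others, write $k\otimes k-1=(k-1)\otimes k+1\otimes(k-1)$. The operator $k-1$ annihilates constants and acts only near $b$. In the first summand, we may thus replace $L$ by $L(x,y)+\log(s|w(y)|)$ and use (R2). The second summand is treated in the same way. Moreover, $W_2(x,x)$ vanishes outside $\mathcal L$ and is $O(\log n)$ on $\mathcal L$. By \eqref{reg} and Lemma~\ref{lem:CZ}, $Q(W_2)$ is negligible.

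Next, $0\le\mathsf a\le1$, and $\mathsf a\ell_\rho$ vanishes unless $x,y\in\mathcal L^\rho$. By positivity, $Q(\mathsf a\ell_\e)\ge-C\m(\mathcal L^\rho)$. The kernel $\mathsf a(\ell_\rho-\ell_\e)$ has size $\log n$ on $\mathcal L^\rho$. Hence $-Q(\mathsf a\ell_\rho)$ is bounded above by a negligible variable.

Finally, extend $\mathsf S$ to a homogeneous map of degree one. For $x,y$ within $O(r_0)$ of $b$,
\[
\mathsf Sx-\mathsf Sy=(1+B'(x,y))(x-y),\qquad B'=\pm\eta B+O(\eta^2),
\]
and all derivatives of $B'$ are $O(\eta)$. The derivative of $\ell_\rho$ with respect to $\log|x-y|$ is $-\zeta(|x-y|/\rho)$. Hence the first term of $W$ equals
\[
\mp\eta\,\chi_1(x)\langle M_0e,e\rangle\,\zeta(|x-y|/\rho),
\]
up to a kernel of size $\eta^2$ on the support of $\chi_1$ and a kernel of size $\eta$ on $\mathcal L^\rho$. Both give negligible contributions by Lemma~\ref{lem:CZ}. This proves \eqref{shear}.
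\end{proof}

\subsection{Averaging over rotations}
The group $O(d)$ acts irreducibly on traceless symmetric matrices. By Schur's lemma, there is $c_*>0$ such that every such matrix $M$ satisfies
\begin{equation}\label{schur}
M=c_*\int_{O(d)}\langle M,RM_0R^{\mathsf t}\rangle\,RM_0R^{\mathsf t}\,\dd R .
\end{equation}
With the Haar probability measure of $O(d+1)$, define
\[
\widetilde M(x)=\frac{c_*}{\sigma(\chi_1)}\int_{O(d+1)}\big\langle M_\psi(Rb),RM_0R^{\mathsf t}\big\rangle\,\chi_1(R^{-1}x)\,RM_0R^{\mathsf t}\,\dd R .
\]
Only the rotations with $Rb\in\operatorname{supp}\psi$ contribute, and they have measure $O(s^d)$. By the rotation invariance of the gas and Lemma~\ref{lem:cell},
\[
\|\mathsf T(\widetilde M)\|_{\Psi1}\lesssim(s/r_0)^d\,\|\mathsf T(\chi_1M_0)\|_{\Psi1}\lesssim\eta n\log n+\eta^{-C}\log^2n .
\]

To compare $\widetilde M$ with $M_\psi$, fix $x$ and condition on $y=R^{-1}x$, which lies within $O(r_0)$ of $b$. Then $R=R'R_y$, where $R_y=1+O(r_0)$ is a rotation sending $y$ to $b$, and $R'$ is uniform among the isometries sending $b$ to $x$. Since $|\nabla M_\psi|\lesssim1/s$, \eqref{schur} gives $\widetilde M(x)-M_\psi(x)=O(\eta)$. The derivatives of order $k\ge1$ of this difference are $O((\eta/\rho)^k)$. The corresponding kernel thus has size $\eta$ on a cap of radius $O(s)$, and $\|\mathsf T(\widetilde M-M_\psi)\|_{\Psi1}\lesssim\eta n$ by Lemma~\ref{lem:CZ}. Together with \eqref{red},
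\[
\|Q(K_\psi)\|_{\Psi1}\lesssim\eta n\log n+\eta^{-C}\log^2n .
\]
Since $\eta=n^{-c}$ with $c$ small, this proves Proposition~\ref{prop:stress}. \qed

\appendix

\section{Properties of the logarithmic kernel on the sphere}\label{A:sphere}

\paragraph{\bf Conformal covariance}
Let $z=a_s$. The map $I$ is an inversion centered at $z$, composed with the reflection through $z$. Hence
\[
|Ix-Iy|=\frac{(1-|z|^2)\,|x-y|}{|x-z|\,|y-z|},
\]
and the Jacobian of $I$ on $\bS$ is $P_z$. A change of variables gives, up to additive constants,
\begin{equation}\label{conf}
GP_z=-\log|\cdot-z|,\qquad(GU)\circ I=G\big((U\circ I)P_z\big)\quad\text{if }\sigma(U)=0 .
\end{equation}
The first identity implies $h(z)=\sigma(hP_z)$. With $r=1-\tau$ and $t=\langle a,y\rangle$, a direct computation gives
\[
\partial_rP_{ra}=P_{ra}\,\frac{2d\,\big(t(1+r^2)-2r\big)}{(1-r^2)\,|y-ra|^2}=-\frac2{1-r^2}\dv\big(P_{ra}\,(a-ty)\big).
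\]
This is the identity $\dv\psi_a=\tau\partial_\tau P_{a_\tau}$ used in Section~\ref{sec:interp}.

\medskip
\paragraph{\bf Covariances}
On spherical harmonics of degree $l\ge1$, $G$ has the eigenvalue $g_l=\frac{\Gamma(d)\Gamma(l)}{2\Gamma(l+d)}\asymp l^{-d}$; see \cite{Bec}. Let $p_l(s)$ be the eigenvalue of the kernel $P_{a_s}(y)$. As a function of the hyperbolic radius $r$ of $a_s$, it solves
\[
\big((\sinh r)^d\,p_l'\big)'=l(l+d-1)(\sinh r)^{d-2}p_l,\qquad p_l|_{r=0}=0,\quad p_l|_{r=\infty}=1 .
\]
By the maximum principle, it is non-negative and increasing in $r$. Thus $0\le p_l(\tau)\le p_l(s)$ for $s\le\tau$. The eigenvalues $\beta^{-1}g_l\,p_l(\tau)(2p_l(s)-p_l(\tau))$ of $\Sigma_\tau$ are therefore non-negative.

By \eqref{conf},
\[
\beta\,\mathcal C(a_\tau,b_s)=-\int\log|y-a_\tau|\,\big(P_{b_s}(y)-1\big)\sigma(\dd y).
\]
For $s\le\tau$, one has $\log|y-a_\tau|=\log(|a-b|+\tau)+O\big(\log(2+|y-b|/s)\big)$, and the error has a bounded integral against $P_{b_s}$. This gives \eqref{Sigma}. The same formula shows that $\beta\Sigma_\tau\to g$ as $\tau\to0$, locally uniformly off the diagonal.

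\medskip
\paragraph{\bf Proof of \eqref{det1}}
Let $I,I'$ be the involutions for $(a,s)$ and $(a,s')$, with $s\le s'$. If $s\asymp s'$, then $I\circ I'$ ranges over a compact set of M\"obius maps, which gives the first bound. In general, let $\|f\circ I\|_{C^{4d}}\le1$, and split $f$ with the cutoff $\zeta(|y-a|/8s')$. The inner part is bounded, so it contributes $O(n(s')+\Lambda(a,s'))$. For the outer part, the two coordinates are related by
\[
\frac w{|w|^2}=\frac s{s'}\,\frac{w'-w_0}{|w'-w_0|^2},\qquad|w_0|\le1,\quad|w'|\ge3 .
\]
Hence the outer part is regular at $(a,s')$.

\medskip
\paragraph{\bf Proof of \eqref{det2}}
Let $s=2^{-k}$, and let $(U_i)$ be an orthogonal basis of non-constant spherical harmonics, normalized by $\|U_i\|_\infty=1$. If $\|F\|_{C^{4d}}\le1$, then $F=\sigma(F)+\sum_ic_iGU_i$, where $|c_i|$ is bounded by a fixed summable sequence. By \eqref{conf}, $\Lambda_k$ is at most a constant times a fixed average of the variables $|\nu(Gu_i)|$, where $u_i=(U_i\circ I)P_z$.

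Each $u=u_i$ has mean zero and satisfies $|u|\lesssim s^d(s+|y-a|)^{-2d}$. Let $E_j=\{|y-a|\le2^{1-j}\}$, so that $E_0=\bS$. Let $v_j=(u-\bar u_j)\1_{E_j}$, where $\bar u_j$ is the average of $u$ over $E_j$. Then
\[
u=v_k+{\textstyle\sum_{j<k}}(v_j-v_{j+1}),\qquad|\sigma(u\1_{E_j})|=|\sigma(u\1_{E_j^c})|\lesssim2^{-(k-j)d}.
\]
Hence the term of index $j$ is $O(2^{-(k-j)d})$ times an atom at $(a,2^{-j})$.

\section{Gaussian multiplicative chaos}\label{A:GMC}

The following statement collects known results in the form that we use.

\begin{fact}\label{fact:GMC}
Let $\tau_n\to0$ and $t_n=\log(1/\tau_n)$. Let $Y_n$ be smooth centered Gaussian fields on $\bS$ such that, uniformly,
\[
\beta\,\bE[Y_n(a)Y_n(b)]=-\log(|a-b|+\tau_n)+O(1).
\]
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Suppose that the left side converges to $g$ locally uniformly off the diagonal, and let $-1<\hg\le1$. Then $\vartheta(\tau_n)e^{\gamma Y_n}\sigma/\bE e^{\gamma Y_n}$ converges in law to a finite, non-zero random measure $\mu^{\hg}$ without atoms. The limit depends only on $d$ and $\hg$.
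\item If $\hg>1$, then $\log\big(\tau_n^{-d}\int e^{\gamma Y_n}\dd\sigma\big)-\gamma\sqrt{2d/\beta}\,\big(t_n-\frac3{4d}\log t_n\big)$ is tight.
\end{enumerate}
\end{fact}

In a stereographic chart, $g$ is the Euclidean logarithmic kernel plus a smooth function. For mollifications of such a field on a compact set, (a) is proved in \cite{Ber} when $|\hg|<1$, and in \cite{JSW,Lac}, following \cite{DRSV}, when $\hg=1$. By \cite[Thm~1.1]{JS}, convergence in law to a non-atomic chaos is preserved when the covariances are modified by a uniformly bounded kernel which tends to $0$ locally uniformly off the diagonal. The reference measures in that theorem may depend on $n$, which allows for the factor $\vartheta$. This gives (a) outside any small cap. The cap itself is covered by the opposite chart, and its limiting mass tends to $0$ with its radius.

For star-scale invariant fields on $[0,1]^d$, cut off at scale $e^{-t}$, \cite[Thm~2.2]{MRV} states that the exponential of the quantity in (b) converges in law to a positive finite limit. A hemisphere is bi-Lipschitz to the cube, and the two covariances then differ by $O(1)$. By the Gaussian interpolation formula, the two values of $\bE\Phi(\log\int e^{\gamma Y_n})$ differ by $O(\|\Phi'\|_\infty+\|\Phi''\|_\infty)$. As in the proof of Theorem~\ref{thm:max}, this transfers tightness to each hemisphere, and hence to $\bS$.

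\end{document}
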